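\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wM}{\widetilde M}

\title[Generic Ricci flow in dimension three]{Generic three-dimensional Ricci flows have Type I first singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

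\begin{document}

\begin{abstract}
We study the first singular time of the Ricci flow on a closed orientable three-manifold, with no symmetry or curvature assumption. We prove a global theorem and a local one. The global theorem says that for a Baire generic initial metric, the flow either exists for all time, shrinks to a round point, or forms finitely many nondegenerate neckpinches. In particular, Type II singularities are not generic. The local theorem says that at a cylindrical singularity the rescaled flow either has the Angenent--Knopf asymptotics or converges exponentially. The main point is that the difference of two flows with exponentially converging necks is trapped in a cone of nondecaying modes.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected orientable three-manifold. A smooth metric $g$ on $M$ generates a Ricci flow
\[
\partial_t g=-2\Ric
\]
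on a maximal interval $[0,T)$, where $T=T(g)$. If $T<\infty$, the flow is of \emph{Type I} when $(T-t)\max|\Rm|$ stays bounded, and of \emph{Type II} otherwise. We write
\[
r=\sqrt{T-t},\qquad \tau=-\log(T-t).
\]
The metrics $r^{-2}g$ form an orbit of the rescaled flow, whose fixed points up to diffeomorphism are the shrinking solitons. The nonflat ones in our setting are the spherical space forms, the cylinder
\[
\cC=\big(S^2\times\R,\ \bar g(t)=-2t\,g_{S^2}+dz^2\big),\qquad t<0,
\]
and its quotient $\cC/\Z_2$ by $(\theta,z)\mapsto(-\theta,-z)$. Singularities modeled on either of the last two are called \emph{cylindrical}; see Definition \ref{DefCyl}.

The type of a flow is not determined by the limiting soliton. It depends on how the orbit approaches that soliton. Let $y=z/r$ be the rescaled coordinate along the axis. We call a cylindrical singularity a \emph{nondegenerate neckpinch} if, for bounded $y$, the scalar curvature satisfies
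\begin{equation}\label{EqND}
(T-t)R=1-\frac{y^2+2}{4\tau}+o(\tau^{-1}).
\end{equation}
This is the behavior found by Angenent--Knopf \cite{AK} for a class of rotationally symmetric metrics.

\subsection{Avoiding Type II singularities}
Hamilton \cite[Section 3]{H95} described a Type II singularity, the degenerate neckpinch, as the borderline between a neck that pinches and a neck that opens up. Such flows were studied numerically by Garfinkle--Isenberg \cite{GI}, and were constructed in rotational symmetry by Gu--Zhu \cite{GZ} and Angenent--Isenberg--Knopf \cite{AIK}. It is a long-standing expectation that Type II singularities do not occur for generic initial metrics. We confirm this.

Give the space of metrics the $C^\infty$ topology. Let $\cG$ be the set of metrics with $T<\infty$ whose flow either shrinks to a round point, or has finitely many singularities at time $T$, all of them nondegenerate neckpinches.

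\begin{Thm}\label{ThmGlobal}
The set $\cG$ is open, and every flow starting in $\cG$ is of Type I. The set of metrics with $T<\infty$ that are not in $\cG$ is meager. In particular, the metrics that develop a Type II singularity form a meager set.
\end{Thm}

If $M$ is not aspherical, every Ricci flow on $M$ becomes singular in finite time \cite{H95,P3,CM}. This gives the following.

\begin{Cor}
If $M$ is not aspherical, for example if $M=S^3$ or $M$ is a nontrivial connected sum, then $\cG$ is open and dense in the space of all metrics.
\end{Cor}

The closest earlier results concern mean curvature flow. Sun--Xue showed that generic initial perturbations avoid closed nonspherical shrinkers \cite{SX1}. They then studied normal forms, stability and genericity of nondegenerate cylindrical singularities \cite{SX2,SX3}. Sz\'ekelyhidi \cite{Sz} proved the analogue of our genericity statement for surfaces in $\R^3$, and Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS} extended it to all singular times. For the Ricci flow, Isenberg--Knopf--\v Se\v sum \cite{IKS} studied neckpinches of warped Berger metrics in dimension four, and Fang--Li \cite{FL} proved strong uniqueness of cylindrical tangent flows. We know of no earlier result that excludes Type II singularities for generic three-dimensional Ricci flows. Unlike \cite{DHS}, we treat only the first singular time.

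\subsection{Ideas of the proofs}
We follow the scheme of \cite{SX1}. One first uses the linearized flow along the orbit to bring an initial perturbation into a cone around certain eigenfunctions of the limiting shrinker. One then shows that the nonlinear flow preserves this cone. In \cite{SX1} the cone surrounds the first eigenfunction, and it is reached by positivity and a Harnack inequality. On the cylinder the first eigenfunction only changes the singular time, so we need a second one. We use the mode that is linear in $y$ on $\cC$, and the quadratic mode on $\cC/\Z_2$. We reach them by backward uniqueness. This use of low Hermite modes goes back to Herrero--Vel\'azquez \cite{HV} for the semilinear heat equation on the line; see also \cite{SX3,Sz}.

Two Ricci flows do not lie in a common ambient space, and this causes two difficulties. First, their difference needs a gauge. We take the gauge from the stability theorem of Bamler--Kleiner \cite{BK} down to a scale that is a small power of the size of the perturbation, and then continue it locally along the neck. Second, we must compare the positions of the two singularities. A pinching sphere separates its neck, so it meets any fixed arc that crosses the neck. Its position is therefore one real number. By the pigeonhole principle, a nonmeager set of bad metrics contains pairs whose singularities are very close to each other. The cone argument shows that there are no such pairs.

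\subsection{Asymptotics of cylindrical singularities}
The argument above needs the neck to be very long and very round. The next theorem provides this. Its first part is the counterpart of known alternatives for the semilinear heat equation \cite{FK} and for mean curvature flow \cite{SX2}. We prove it from the equations for the curvature, without fixing a gauge.

\begin{Thm}\label{ThmLocal}
Suppose that $T<\infty$ and that the flow does not shrink to a round point.
\begin{enumerate}
\item Every cylindrical singularity is either a nondegenerate neckpinch or is degenerate in the sense of Definition \ref{DefDeg}. In the second case, $(T-t)R=1+O(e^{-\tau/4})$ for bounded $y$.
\item If no singularity is degenerate, then there are finitely many singularities, and $(T-t)\max R\to1$.
\end{enumerate}
\end{Thm}

\subsection{Organization of the paper}
Section \ref{SSetup} states the results we quote and the equations for the curvature. Section \ref{SLocal} proves Theorem \ref{ThmLocal}. Sections \ref{SGlobal} and \ref{SOpen} prove the meagerness and the openness in Theorem \ref{ThmGlobal}. The appendices contain the linear analysis on the cylinder and the construction of coordinates on a degenerate neck.

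\section{The setup}\label{SSetup}

\subsection{Background results}
The constants below are uniform for initial metrics in a small neighborhood of a given metric and for bounded times.

\begin{Thm}[Perelman \cite{P1,P2}]\label{ThmP}
If $|\Rm|(x_j,t_j)\to\infty$ along a sequence of such flows, then the flows rescaled by $R(x_j,t_j)$ subconverge smoothly to a $\kappa$-solution. A $\kappa$-solution that has a zero sectional curvature, or two ends, is a shrinking cylinder or a $\Z_2$-quotient of one. Moreover,
\[
|\Rm|\le C(1+|R|),\qquad |\nabla\Rm|\le C(1+|R|)^{3/2},\qquad |\partial_tR|\le C(1+R^2).
\]
\end{Thm}

The same holds on the universal cover $\wM$, where the quotient cannot occur. We will often use the following consequence, which we call \emph{persistence of necks}. Suppose that at some point $R$ is large and the smallest sectional curvature is small compared with $R$. Then the rescaled flow is close to a shrinking cylinder on a large ball. It stays close for any prescribed fraction of the remaining lifetime of that cylinder, or until time $T$. This follows by compactness from Theorem \ref{ThmP} and the uniqueness of complete flows with bounded curvature.

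\begin{Thm}[Bamler \cite{B1,B2}]\label{ThmB}
Let $t_j\to T<\infty$ and $|\Rm|(x_j,t_j)\to\infty$. A subsequence of the conjugate heat kernel measures based at $(x_j,t_j)$ converges to a conjugate heat flow $\nu_t$ of probability measures. There are points $o_t$ such that
\begin{equation}\label{EqTail}
\nu_t\{d_t(o_t,\cdot)\ge Ar\}\le Ce^{-A^2/C}\qquad\text{for all }A>0 .
\end{equation}
Every sequence of parabolic blowups about time $T$, pointed at $o_t$, subconverges smoothly to a nonflat shrinking soliton, and $\nu$ converges to its Gaussian measure. All these solitons have the same entropy.
\end{Thm}

If one of these solitons is compact, the flow shrinks to a round point by \cite{H82}, and it is of Type I. Otherwise they all equal $\cC$, or they all equal $\cC/\Z_2$. For large $A$, the closed balls $\bar B_t(o_t,Ar)$ at the late times $\tau\in4\mathbb N$ are then nested, so they have a common point.

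\begin{Def}\label{DefCyl}
In this situation, a point $x$ with $d_t(x,o_t)=O(r)$ is called a \emph{cylindrical point}. Two such points define the same \emph{singularity} if their distance is $O(r)$.
\end{Def}

In every blowup limit a cylindrical point lies on $\{z=0\}$. We use the same terms for lifts to $\wM$.

Let $g^0,g^1$ be two Ricci flows. A \emph{comparison map} is a family $\phi_t$ of local diffeomorphisms whose inverses solve the harmonic map heat flow from $g^1$ to $g^0$. As long as it is small, the difference $h=\phi_t^*g^1-g^0$ solves the Ricci--DeTurck equation over $g^0$:
\begin{equation}\label{EqRD}
\partial_th=\Delta_Lh+h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h,\qquad |\partial_t\phi|\le C|\nabla h|.
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian. The next statement is the strong stability theorem of \cite{BK}, restricted to smooth flows. Its canonical neighborhood hypothesis holds, after a fixed rescaling, by Theorem \ref{ThmP}.

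\begin{Thm}[{Bamler--Kleiner \cite[Theorem 1.7]{BK}}]\label{ThmBK}
There are $E\ge1$ and $C$ with the following property. Suppose that $g^0,g^1$ are smooth on $[0,t']$, that $t_0<t'$, and that a diffeomorphism $\phi_{t_0}$ satisfies $|h|\le\eps(1+|\Rm_{g^0}|)^E$ at time $t_0$. Then $\phi_{t_0}$ extends to a comparison map on
\[
\{C\eps(1+|\Rm_{g^0}|)^E<1\}\subset M\times[t_0,t'],
\]
and $|h|\le C\eps(1+|\Rm_{g^0}|)^E$ there. The constants do not depend on $t_0$ or $t'$.
\end{Thm}

\subsection{The curvature equations on a neck}
Let $S=Rg-2\Ric$. Its eigenvalues $\lambda\ge\lambda_2\ge\lambda_3$ are twice the principal sectional curvatures. Write $\Box=\partial_t-\Delta$, acting on tensors in Uhlenbeck's moving frames. Then
\[
\Box S=S^2+S^\#,\qquad \dv S=0,
\]
where $S^\#$ is the adjugate. On a neck, $\lambda$ is simple and has a unit eigenvector $e$. Put
\[
S=\lambda(e\otimes e+P),\qquad p=\tr P,\qquad u=t+\lambda^{-1},
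\]
where $P$ acts on $e^\perp$. On an exact cylinder, $P=0$ and $u$ is the singular time. We denote by $P^\circ$ the trace-free part of $P$ on $e^\perp$, and by $g_S$ the spherical part of the cylinder metric.

Let $Q=\sum_i\langle(1-P)\nabla_ie,\nabla_ie\rangle$. Differentiating $Se=\lambda e$ and using $R=\lambda(1+p)$, we get
\begin{align}
\Box\lambda&=\lambda^2(1+\det P)-2\lambda Q,\notag\\
\Box p&=\lambda(|P|^2-p\det P)+2(1+p)Q+2\langle\nabla\log\lambda,\nabla p\rangle.\label{Eqp}
\end{align}
Write $O_2$ for smooth expressions that are at least quadratic in $(P,\nabla S)$. The same computation, together with the evolution equation of $\nabla \Rm$, gives
\begin{equation}\label{EqLin}
\Box u=O_2,\qquad \Box e=O_2,\qquad \Box P=-2\lambda P^\circ+O_2,\qquad \Box\nabla S=\Rm*\nabla S.
\end{equation}

\section{Dynamics near the cylinder}\label{SLocal}

In this section we work on $\wM$. Statements about later times are understood to hold as long as $t<T$.

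\subsection{The distance to the cylinder}
Given $(x,t)$ with $\lambda(x,t)>0$, rescale so that $\lambda(x,t)=1$. Let $d$ be the distance from $x$ at that time, and set
\[
\cE=\min\{1,\ |\lambda-1|+|\lambda_2|+|\lambda_3|+|\nabla S|\},\qquad m(x,t)=\sup_{\wM}\frac{\cE}{(1+d)^q}.
\]
The exponent $q$ is fixed in the next lemma. For fixed $x$ we use $s=\log\lambda(x,t)$, computed in the original scale, as the time variable. While $x$ lies on a neck, we have $ds/dt\ge e^s/2$.

\begin{Lm}\label{LmFar}
There are $q\ge2$ and $A_0,C,\dt_0>0$ such that the following holds. If $m\le\dt_0$ and $\lambda\ge\dt_0^{-1}$ at $(x,t)$, then at the point $x$
\begin{gather}
m(s+s')+e^s|u(s+s')-u(s)|\le Cm(s)\qquad\text{for }0\le s'\le4,\label{EqStep}\\
m(s+4)\le\max\Big\{e^{-4}m(s),\ \sup_{d\le A_0}\cE(s+4)\Big\}.\label{EqFar}
\end{gather}
\end{Lm}

\begin{proof}
Normalize so that $\lambda(x,t)=1$ and $t=-1$, and write $m=m(s)$. Until $q$ is chosen, the constants do not depend on it. By persistence of necks there is $\eps_1>0$ such that, around every point with $\cE\le\eps_1$, the flow is very close to $\cC$ during $[-1,-e^{-5}]$. Define $Y$ by $m(1+Y)^q=\eps_1$. The ball $B=\{d\le Y\}$ is a chain of such necks.

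Let $\rho$ be a time-independent smoothing of $d$ on $B$, with $d\le\rho\le d+C$ and $|\nabla\rho|+|\nabla^2\rho|\le C$. By \eqref{EqLin}, the quantity $W=(u,P,\nabla S)$ satisfies $\Box|W|\le C|W|$. Initially $|W|\le Cm(1+d)^q$. On $\partial B$ we have $|W|\le C=C\eps_1^{-1}m(1+Y)^q$ at all times. Since $|\Delta(q+\rho)^q|\le C(q+\rho)^q$, the maximum principle gives
\[
|W|\le Cm(q+\rho)^q\qquad\text{on }B\times[-1,-e^{-5}].
\]

During this time, distances along the chain shrink at most by a factor $2$, up to an additive constant. At time $s+s'$ the unit of length is $e^{-s'/2}$. So in terms of the normalized distance $d$ at that time,
\[
\cE(s+s')\le Cm\,(q+C+2e^{-s'/2}d)^q\qquad\text{on }B.
\]
If $C$ is large, the right side is at least $1$ outside $B$. Hence the bound holds everywhere. Now note that $2e^{-2}<1/3$. Choose $q$ with $C2^{-q}\le e^{-4}$, and then $A_0$ with $q+C+d/3\le(1+d)/2$ for $d\ge A_0$. This gives \eqref{EqFar}. The two displayed bounds give \eqref{EqStep}.
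\end{proof}

\begin{Def}\label{DefDeg}
A cylindrical point $x$ is \emph{degenerate} if $m(x,t)=O(r^{1/2})$.
\end{Def}

\subsection{An invariant cone for the curvature}
Fix $x$, and suppose that $m\le\dt_0$ and $\lambda\ge\dt_0^{-1}$ from a time $s_0$ to the time $s$. Define, at the point $x$,
\[
\mu(s)=\sup_{s_0\le s'\le s}e^{-(s-s')/4}m(s'),\qquad b=\lambda^{1/2}|\nabla u|,\qquad \sigma=b+|p|.
\]
Clearly $\sigma\le Cm\le C\mu$. In the next proposition $o(\mu)$ means $o(\mu(s))$, uniformly as $\mu(s)\to0$ and $s-s_0\to\infty$.

\begin{Prop}\label{PropModes}
Normalize so that $\lambda(x,t)=1$ and $t=-1$ at time $s$. There are cylindrical coordinates with $z(x)=0$, and numbers $a_i=O(\mu)$, such that
\begin{equation}\label{EqModes}
\begin{gathered}
u=a_0+a_1z+a_2(z^2+2t)+o(\mu),\\
P=-2a_2g_S+o(\mu),\qquad \nabla e=\tfrac12\lambda u_zg_S+o(\mu),
\end{gathered}
\end{equation}
with all derivatives, on compact subsets of $\cC$. At the point $x$ we have $\partial_tu=-p/2+o(\mu)$. For $0\le s'\le1$ and a fixed constant $C_0$, we also have
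\begin{equation}\label{EqODE}
\begin{gathered}
b(s+s')=e^{s'/2}b(s)+o(\mu),\qquad p(s+s')=p(s)+o(\mu),\\
m(s+s')\le C_0\sigma(s)+o(\mu).
\end{gathered}
\end{equation}
\end{Prop}

\begin{proof}
The expansions \eqref{EqModes} are proved in Appendix \ref{AppCurv}. They imply all the other statements except the last inequality. They also give $\sup_{d\le A_0}\cE(s+s'-4i)\le C_0\sigma(s)+o(\mu)$ for each fixed $i\ge0$, with $C_0$ independent of $i$. Apply \eqref{EqFar} $k$ times and use $m(s+s'-4k)\le e^k\mu$. We get
\[
m(s+s')\le C_0\sigma(s)+e^{-3k}\mu+o(\mu),
\]
and $k$ is arbitrary.
\end{proof}

\begin{Cor}\label{CorCone}
Given $K\ge2C_0$, there is $\dt>0$ with the following property. Suppose that $s_1-s_0\ge\dt^{-1}$ and $\mu\le\dt$ on $[s_1,s_2]$.
\begin{enumerate}
\item With $C$ independent of $K$,
\[
\mu(s_2)\le Ce^{3(s_2-s_1)/4}\mu(s_1),\qquad |u(s_2)-u(s_1)|\le Ce^{-s_1}\mu(s_1).
\]
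\item If $\mu(s_1)\le K\sigma(s_1)$, then $\mu(s_2)\le2K\sigma(s_2)$ and $\sigma(s_2)\ge\frac12e^{-(s_2-s_1)/8}\sigma(s_1)$.
\end{enumerate}
\end{Cor}

\begin{proof}
By \eqref{EqODE}, we have $\mu(s+s')\le\max\{e^{-s'/4}\mu(s),\,C_0\sigma(s)+o(\mu)\}$. Hence $\sigma+\mu/(10C_0)$ grows at most by the factor $e^{3/4}$ in unit time. This gives the first bound in (1). The second follows by integrating $|du/ds|\le Ce^{-s}\mu$.

If $\mu(s)\le K\sigma(s)$, then $\sigma(s+s')\ge e^{-1/8}\sigma(s)$ for $s'\le1$. It follows that $\mu(s+s')\le 2K\sigma(s+s')$ and $\mu(s+1)\le K\sigma(s+1)$. Induction gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{ThmLocal}}
\begin{proof}
{\bf Step 1, the dominant mode.}
Let $x_0$ be a cylindrical point. At $x_0$ we have $m\to0$, $s-\tau\to0$ and $u\to T$. If $e^{s/4}m(s)$ is bounded, then $x_0$ is degenerate. In that case, integrating $|\partial_tu|\le C\mu$ from $t$ to $T$ gives
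\begin{equation}\label{EqDeg}
m(x_0,t)+|r^2\lambda(x_0,t)-1|=O(r^{1/2}).
\end{equation}
This implies the stated bound for $R$.

Suppose instead that $e^{s/4}m(s)$ is unbounded. Then $m=\mu$ at arbitrarily late times, and at those times $\mu\le2C_0\sigma$ by \eqref{EqODE}. By Corollary \ref{CorCone}(2), we have $0<\mu\le4C_0\sigma$ at all late times. Fix $\theta>0$. If $b\ge\theta|p|$ at a sufficiently late time, then \eqref{EqODE} shows that this inequality is preserved at unit steps and that $b$ grows geometrically. This contradicts $m\to0$. Hence, with $p_0=p(x_0,t)$,
\[
b=o(|p_0|),\qquad 0<\mu\le C|p_0|.
\]

{\bf Step 2, the equation for the neutral mode.}
Let $\hat p$ be the product of $p$ and a cutoff function of $r^2S$. We take the cutoff to be supported near the eigenvalues $(1,0,0)$ and equal to $1$ on a smaller neighborhood of them. By \eqref{Eqp} and Theorem \ref{ThmP},
\[
|\hat p|\le C\cE,\qquad r^2|\Box\hat p|\le C\cE^2,\qquad \cE\le C|p_0|(1+d)^q.
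\]
Put $\bar p=\int_M\hat p\,d\nu_t$. By \eqref{EqTail}, we may compute $\bar p$ and its derivative from \eqref{EqModes}. In the normalized scale, up to errors $o(p_0^2)$, we have $|P|^2=p_0^2/2$ and $Q=p_0^2y^2/8$, and the last term of \eqref{Eqp} vanishes. The Gaussian mean of $y^2$ is $2$. Therefore
\[
\bar p=(1+o(1))p_0,\qquad \frac{d\bar p}{d\tau}=r^2\int_M\Box\hat p\,d\nu_t=(1+o(1))\bar p^2.
\]
Since $\bar p\ne0$, we get $p_0=-(1+o(1))/\tau$. Integrating $\partial_tu=-p/2+o(\mu)$ at $x_0$ and using \eqref{EqModes}, we find
\begin{equation}\label{EqProfile}
u-T=\frac{r^2}{4\tau}\big(y^2-2+o(1)\big),\qquad p=-\frac{1+o(1)}\tau
\end{equation}
for bounded $y$. As $R=(1+p)/(u-t)$, this gives \eqref{EqND} and proves (1).

{\bf Step 3, a neighborhood of a nondegenerate neckpinch.}
Let $A$ be large, and put $N_t=\bar B_t(x_0,Ar)$. We claim that at all late times
\begin{equation}\label{EqN}
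\mu\le \frac{CA}\tau\ \text{ and }\ \sigma\ge\frac1{2\tau}\ \text{ on }N_t,\qquad u-T\ge\frac{A^2r^2}{5\tau}\ \text{ on }\partial N_t,
\end{equation}
with $C$ independent of $A$. Here $\mu$ is computed starting from a fixed late time.

Only the bound on $\mu$ needs an argument. Consider the supremum that defines $m(x,t)$ for $x\in N_t$. The points with $d\le A$ contribute at most $CA/\tau$, by \eqref{EqModes} and \eqref{EqProfile}. The points with $d\ge A$ contribute at most $C/\tau$, because $m(x_0,t)\le C/\tau$ and $q\ge2$. By the nesting of the necks, the rescaled distance from $x$ to $x_0$ was at most $CA$ at earlier times. So the same bound held then, and \eqref{EqN} follows.

Let $x\in\partial N_{t_1}$ with $t_1$ late, and let $r_1,\tau_1,s_1$ be the values at $(x,t_1)$. As long as $\mu\le\dt$, Corollary \ref{CorCone}(1) shows that $u(x,\cdot)$ changes by at most $C'Ar_1^2/\tau_1$. Fix $A$ with $A^2/5\ge2C'A+1$. Then
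\begin{equation}\label{EqCollar}
\lambda(x,t)^{-1}=u-t\ge T-t+r_1^2/\tau_1.
\end{equation}
Thus $e^{s-s_1}\le2\tau_1$, and so $\mu\le CA\tau_1^{-1/4}<\dt$. By continuity, these bounds hold until time $T$.

Now fix a late time $t_0$. A point of $N_{t_0}$ either stays in $N_t$ for all $t\ge t_0$, or reaches $\partial N_{t_1}$ at some time $t_1\ge t_0$. In the first case it defines the same singularity as $x_0$. In the second case its curvature stays bounded. By \eqref{EqProfile} and \eqref{EqCollar}, we have $(T-t)\max_{N_{t_0}}R\to1$. Points of the collar $\{Ar(t_0)/2\le d_{t_0}(x_0,\cdot)\le Ar(t_0)\}$ reach $\partial N_{t_1}$ after a bounded increase of $\tau$. So the flow is uniformly smooth on this collar.

{\bf Step 4, the Type I bound.}
Assume that no singularity is degenerate, and let $|\Rm|(x_j,t_j)\to\infty$. Pass to a subsequence and take the associated $\nu$ and $x_0$. Project $N_{t_0}$ to $M$. Let $\chi$ be a time-independent cutoff that is supported in $N_{t_0}$ and equals $1$ on the region enclosed by the collar. Then $|\Box\chi|\le C$, and $\int\chi\,d\nu_t\to1$ by \eqref{EqTail}. Integrating $\Box\chi$ against the conjugate heat kernel based at $(x_j,t_j)$ gives
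\[
\limsup_{j\to\infty}\Big|\chi(x_j)-\int\chi\,d\nu_t\Big|\le C(T-t).
\]
Hence $x_j\in N_{t_0}$ for large $j$. Taking for $x_j$ the maximum points of $R$ gives $(T-t)\max R\to1$. If there were infinitely many singularities, we could take the $x_j$ in distinct ones. This is impossible, because $N_{t_0}$ meets only one singularity.
\end{proof}

\section{The genericity theorem}\label{SGlobal}

By Theorem \ref{ThmLocal}, flows starting in $\cG$ are of Type I, and every other flow with $T<\infty$ has a degenerate point. In this section we show that the metrics with a degenerate point form a meager set.

\subsection{Degenerate necks and the linearized flow}
We normalize a flow by replacing $g$ with $g/T(g)$, so that $T=1$. A cylindrical point $x\in\wM$ of a normalized flow is \emph{$K$-degenerate} if
\[
m(x,t)+|r^2\lambda(x,t)-1|\le Kr^{1/2}\qquad\text{for }r\le1/K.
\]
When the model is $\cC/\Z_2$, we also require $d_t(x,\iota x)\le Kr$ for these $r$, where $\iota$ is a specified deck transformation of order two. By \eqref{EqDeg}, every degenerate point is $K$-degenerate for some $K$. Put $c=1/(100q)$.

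\begin{Lm}\label{LmChart}
Let $x$ be $K$-degenerate. For small $r$ there are spacetime coordinates around $x$, defined on the part $\{|z|\le3r^{1-c}\}$ of the shrinking cylinder, with the following properties.
\begin{enumerate}
\item The metric and the time vector field differ from those of the cylinder by $O(r^{1/4})$, in scale-invariant $C^{10}$ norms.
\item If the model is $\cC$, then $z(x)=o(r)$.
\item If the model is $\cC/\Z_2$, then $z(x)=O(r)$ and $\iota$ acts by $(\theta,z)\mapsto(-\theta,-z)$.
\end{enumerate}
The bounds are uniform for fixed $K$.
\end{Lm}

This lemma is proved in Appendix \ref{AppChart}.

For a symmetric two-tensor $h$ on the time $-1$ slice of $\cC$, put
\[
\|h\|=\sup_{(\theta,z)}\,(1+|z|)^{-3}\,|h|_{C^{2,1/2}(B_1(\theta,z))}.
\]
Let $\cL h$ be obtained by solving $\partial_th=\Delta_Lh$ on $\cC$ until $t=-e^{-2}$, and then rescaling to time $-1$. Let $\bar a(z)$ be the spherical mean of the coefficient of $g_S$ in $h$. Let $c_0(h),c_1(h),c_2(h)$ be the coefficients of $H_0=1$, $H_1=z$, $H_2=z^2-2$ in the Hermite expansion of $\bar a$ in $L^2(e^{-z^2/4}dz)$.

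\begin{Lm}\label{LmLinear}
We have $\cL(H_ig_S)=e^{2-i}H_ig_S$ and $c_i(\cL h)=e^{2-i}c_i(h)$. If $c_0(h)=c_1(h)=c_2(h)=0$, then $\sup_j\|\cL^jh\|\le C\|h\|$.
\end{Lm}

This lemma is proved in Appendix \ref{AppLin}. For the model $\cC$, put $I=\{0,1\}$ and $\Lambda=e$. For the model $\cC/\Z_2$, put $I=\{0,2\}$ and $\Lambda=1$. In the second case we consider only $\iota$-invariant tensors, and for these $c_1=0$. Define
\[
v(h)=\sum_{i\in I}|c_i(h)|,\qquad w(h)=\sup_{j\ge0}\Big\|\cL^j\Big(h-\sum_{i\in I}c_i(h)H_ig_S\Big)\Big\|.
\]
In both cases $v+w$ is equivalent to $\|\cdot\|$, and
\begin{equation}\label{EqSplit}
v(\cL h)\ge\Lambda v(h),\qquad w(\cL h)\le w(h).
\end{equation}

\subsection{Proof of the meagerness in Theorem \ref{ThmGlobal}}
\begin{proof}
{\bf Step 1, the setup.}
Fix a countable $C^0$-dense family of smooth compact arcs in $\wM$. Let $x_0$ be a degenerate point with model $\cC$. One of the arcs crosses the neck $N_t=\bar B_t(x_0,Ar)$ from end to end at some late time. After $\tau$ increases by $4$, the new neck lies inside the old one and separates its ends. So a subarc crosses the new neck. Continuing in this way, we obtain nested subarcs. A common point of these defines the same singularity as $x_0$. Thus every degenerate singularity with model $\cC$ has a point on one of our arcs.

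The metrics with a degenerate point are therefore covered by countably many sets $\cB$ of the following kind. We fix an integer $K$ and a model. We also fix an arc $\ell$ if the model is $\cC$, and an involution $\iota$ otherwise. Then $\cB$ consists of the metrics $g$ whose normalized flow has a $K$-degenerate point $x(g)$ with these data, where $x(g)\in\ell$ in the first case.

Suppose that some $\cB$ is not meager. By second countability, there is $g_*\in\cB$ with the following property. For every neighborhood of $(g_*,T(g_*),x(g_*))$, the metrics $g\in\cB$ with $(g,T(g),x(g))$ in that neighborhood form a nonmeager set. Let $g^*(t)$ be the normalized flow of $g_*$, and let $x^*=x(g_*)$.

Let $r_0$ be small, and put
\[
r_j=e^{-j}r_0,\qquad t_j=1-r_j^2,\qquad Y_j=r_j^{-c}.
\]
Constants $C$ may depend on $K$ and $g_*$, but not on $r_0$. Constants $C_*$ may also depend on $r_0$.

{\bf Step 2, entering the cone.}
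The solution operator of $\partial_th=\Delta_Lh$ over $g^*$, from time $0$ to time $t_0$, has dense range in $C^\infty$. Indeed, a distribution that annihilates the range generates a solution of the adjoint system that vanishes at time $0$. This solution is zero by backward uniqueness \cite{LM}.

Fix a smooth compactly supported function $\zeta(z)$. For the model $\cC$, take it odd with $c_1(\zeta g_S)\ne0$. For $\cC/\Z_2$, take it even with $c_2(\zeta g_S)\ne0$. Transplant $\zeta g_S$ to the neck of $g^*$ in $M$ at time $t_0$, and extend it by zero. Choose a smooth tensor $k$ whose evolution $h^k$ is as close as we wish to this tensor at time $t_0$.

The solution with initial value $g^*(0)$ is $g^*+2t\Ric$. On the neck at time $t_0$, the tensor $r_0^2(g^*+2t\Ric)$ is close to $H_0g_S$. For $|\alpha|+|\beta|=1$, consider
\[
h^*=\alpha r_0^2(g^*+2t\Ric)+\beta h^k.
\]
At time $t_0$ it satisfies $|h^*|\le C(1+|\Rm|)$ on $M$. In the rescaled coordinates of Lemma \ref{LmChart}, after a cutoff outside $|z|\le Y_0$, it satisfies $\|h^*\|\le C$ and $v(h^*)\ge1/C$.

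{\bf Step 3, choosing two flows.}
Take a small neighborhood as in Step 1. The corresponding subset of $\cB$ is dense in some open set. This open set contains a segment $\{g+\xi k:0\le\xi\le\xi_0\}$ with $\xi_0$ small. Take $J+1$ equally spaced points on the segment. Approximate them, with errors much smaller than $\xi_0/J$, by members of the subset.

If the model is $\cC$, two of these members have their degenerate points within distance $C/J$ along $\ell$. Otherwise take any two. Let $g^0,g^1$ be their normalized flows and $x^0,x^1$ their degenerate points. The normalization adds a multiple of $g^0$ to the difference. So at time $0$,
\[
g^1-g^0=\eps\big(\alpha r_0^2g^0+\beta(k+o(1))\big),\qquad |\alpha|+|\beta|=1,\qquad \eps\ge\frac{\xi_0}{CJ}.
\]
Now shrink the neighborhood, and each time take $J$ sufficiently large. We obtain a sequence of pairs with $g^i(0)\to g^*(0)$, $x^i\to x^*$ and $\eps\to0$. If the model is $\cC$, we also have
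\begin{equation}\label{EqClose}
d_{g^1(0)}(x^0,x^1)\le\eps^{9/10}.
\end{equation}

We may assume that $\alpha$ and $\beta$ converge. Let $\phi_t$ be the comparison map on $M\times[0,t_0]$ that starts from the identity. Then $h/\eps\to h^*$ smoothly. Lift everything to $\wM$, and use the coordinates of Lemma \ref{LmChart} for $(g^0,x^0)$. By Step 2, the rescaled tensor $h(t_0)$ agrees on $|z|\le Y_0$ with a tensor $h_0$ on the whole cylinder, and
\begin{equation}\label{EqStart}
\|h_0\|\le C\eps,\qquad v(h_0)\ge\eps/C,\qquad |h(t_0)|\le C\eps(1+|\Rm|)\ \text{ on }M.
\end{equation}

{\bf Step 4, continuing the comparison map.}
We construct tensors $h_j$ on the whole cylinder that agree on $|z|\le Y_j$ with $h(t_j)$, rescaled by $r_j$. We claim that if $\|h_j\|\le r_j^{1/8}$, then the construction continues for one more step, and
\begin{equation}\label{EqRec}
\|h_{j+1}-\cL h_j\|\le Cr_j^{1/10}(\|h_j\|+\eps).
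\end{equation}

Rescale $[t_j,t_{j+1}]$ to $[-1,-e^{-2}]$. We first define $\phi$ during this time on $|z|\le0.9Y_j$. We will arrange that the unweighted parabolic $C^{2,1/2}$ norm $D$ of $h$ on this region satisfies
\begin{equation}\label{EqD}
D\le Cr_j^{1/10},\qquad e^{-Y_j/4}D\le r_j\eps.
\end{equation}

Suppose that $\eps\le r_j^{2E+1}$. We then use the map of Theorem \ref{ThmBK}, started at $t_0$. By \eqref{EqStart} it is defined on the neck. Local estimates for \eqref{EqRD} give $D\le C\eps r_j^{-2E}$. Since $Y_j=r_j^{-c}$ and $r_0$ is small, \eqref{EqD} follows.

Suppose that $\eps>r_j^{2E+1}$. For small $\eps$ this forces $j\ge1$. By interior estimates in the previous step, $\phi_{t_j}^*g^1(t_j)$ is close to the cylinder in $C^8$ on $|z|\le Y_j$. By persistence of necks, $\phi_{t_j}^*g^1(t)$ stays close to the shrinking cylinder throughout the step. So does $g^0(t)$. Patch both families to the exact cylinder near $|z|=Y_j$. By the implicit function theorem in uniform H\"older spaces, the harmonic map heat flow between the patched families, started at the identity, exists throughout the step and stays close to the identity. We continue $\phi$ by composing $\phi_{t_j}$ with its inverse.

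Then $h$ is a small solution of \eqref{EqRD} on $|z|\le 0.95Y_j$. Its initial norm is at most $CY_j^3r_j^{1/8}\le Cr_j^{1/10}$. Regard \eqref{EqRD} as a linear system for $h$. The Schauder estimate with an exponential weight in $z$ gives $D\le Cr_j^{1/10}+Ce^{-Y_j/40}$. Since $\eps>r_j^{2E+1}$, \eqref{EqD} follows again. For the model $\cC/\Z_2$ we use even cutoffs, so that $\phi$ commutes with $\iota$.

We now prove \eqref{EqRec}. By Lemma \ref{LmChart} and \eqref{EqD}, $h$ solves a linear system whose coefficients differ from those of $\partial_t-\Delta_L$ on $\cC$ by $O(r_j^{1/10})$ in H\"older norm. Let $\bar h$ be the solution on $\cC$ with initial value $h_j$. Let $\chi$ be a cutoff that equals $1$ on $|z|\le0.8Y_j$ and is supported in $|z|<0.9Y_j$. The tensor $\chi(h-\bar h)$ has zero initial value. Apply the Schauder estimate to it with the weight
\[
(1+|z|)^{-3}\exp\big(-(|z|-Y_j/2)_+\big).
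\]
The logarithm of this weight is uniformly Lipschitz, so the constant is uniform. After absorbing the small terms, we find that the weighted norm of $\chi(h-\bar h)$ is at most
\[
Cr_j^{1/10}\|h_j\|+Ce^{-Y_j/4}D.
\]
The first term comes from the errors that involve $\bar h$. The second comes from the derivatives of $\chi$ multiplying $h$. The region $|z|\le Y_{j+1}$ of the next scale lies well inside $|z|\le Y_j/2$. Cut off $h-\bar h$ between these two regions, rescale it, and add it to $\cL h_j$. This defines $h_{j+1}$ and proves \eqref{EqRec}.

{\bf Step 5, invariance of the cone.}
Write $v_j=v(h_j)$, $w_j=w(h_j)$ and $\eta_j=Cr_j^{1/10}$. By \eqref{EqSplit} and \eqref{EqRec},
\[
v_{j+1}\ge\Lambda v_j-\eta_j(v_j+w_j+\eps),\qquad w_{j+1}\le w_j+\eta_j(v_j+w_j+\eps).
\]
By \eqref{EqStart}, the ratio $(w_j+\eps)/v_j$ is initially bounded by a constant $C_1$ independent of $r_0$. While it is at most $2C_1$, it increases by at most $C\eta_j$ in one step. We fix $r_0$ so small that $\sum\eta_j$ is small and all earlier requirements hold. The ratio then stays below $2C_1$. Consequently,
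\begin{equation}\label{EqGrow}
\|h_j\|+\eps\le Cv_j,\qquad v_i\le C\Lambda^{i-j}v_j\quad\text{for }i\le j.
\end{equation}
Since $v_j\ge\eps/C$, there is a first index $n$ with $\|h_n\|>r_n^{1/8}$. By \eqref{EqRec} we have $n\to\infty$ as $\eps\to0$, and
\begin{equation}\label{EqExit}
\|h_n\|\le Cr_n^{1/8},\qquad v_n\ge r_n^{1/8}/C.
\end{equation}

{\bf Step 6, the two necks correspond.}
We claim that
\begin{equation}\label{EqCenter}
d_{g^1(t_n)}\big(x^1,\phi_{t_n}(x^0)\big)\le Cr_n.
\end{equation}
Consider first the model $\cC/\Z_2$. The map $\phi_t$ is almost an isometry and commutes with $\iota$. So $\iota$ moves $\phi_t(x^0)$ by at most $Cr$. In the coordinates of Lemma \ref{LmChart} for $g^1$, any such point has $|z|\le Cr$. The point $\phi_t(x^0)$ lies in these coordinates at time $t_0$, and \eqref{EqCenter} follows by continuity in $t$.

For the model $\cC$ we have $\Lambda=e$. Then \eqref{EqGrow} and \eqref{EqExit} give
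\[
r_jv_j\le Cr_n^{9/8}\quad\text{for }j\le n,\qquad \eps\le C_*r_n^{9/8}.
\]
Join $x^1$ to $x^0$ as in \eqref{EqClose}, and then follow the curve $t\mapsto\phi_t(x^0)$. At time $t_0$, the path traced so far has length at most $C_*\eps^{9/10}\le C_*r_n^{81/80}$. By \eqref{EqRD} and the estimate in Step 4, the piece added during $[t_j,t_{j+1}]$ has length at most $Cr_jv_j$.

As long as the path stays within distance $r$ of $x^1$, we have $\Ric_{g^1}\ge-Cr^{-3/2}$ on it, because $x^1$ is $K$-degenerate. This bound is integrable in time. So the flow stretches each piece by at most a bounded factor. The total length is therefore at most
\[
C_*r_n^{81/80}+Cnr_n^{9/8}=o(r_n).
\]
By continuity the path does stay within distance $r$ of $x^1$ until time $t_n$. This proves \eqref{EqCenter}.

{\bf Step 7, the contradiction.}
Work at time $t_n$, rescaled by $r_n$. By \eqref{EqCenter}, the image of $\{|z|\le Y_n\}$ lies within distance $2Y_n$ of $x^1$. Both $x^0$ and $x^1$ are $K$-degenerate. So on $|z|\le Y_n$, the eigenvalue $\lambda$ equals $1+O(r_n^{1/4})$ for both metrics $g^0$ and $g^0+h_n$. Let $\lambda'$ be the linearization of $\lambda$ at the cylinder. Subtracting and using \eqref{EqExit}, we get
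\[
|\lambda'(h_n)|\le Cr_n^{1/4}(1+|z|)^6\qquad\text{for }|z|\le Y_n.
\]
The operator $\lambda'$ commutes with rotations. For a rotationally symmetric metric with radius $F$ we have $\lambda=2(1-|\nabla F|^2)/F^2$. Hence the spherical mean of $\lambda'(h_n)$ is $-\bar a$. Integrating against $H_ie^{-z^2/4}$ gives $v_n\le Cr_n^{1/4}$. For small $\eps$ this contradicts \eqref{EqExit}. So every $\cB$ is meager.
\end{proof}

\section{Stability of nondegenerate neckpinches}\label{SOpen}

\begin{proof}[Proof of the openness in Theorem \ref{ThmGlobal}]
Shrinking to a round point is an open condition by \cite{H82}. So let $g\in\cG$ have nondegenerate neckpinches at time $T$, and let $g_j\to g$. By Theorem \ref{ThmLocal}, it is enough to show that for large $j$ the flow of $g_j$ has $T(g_j)<\infty$ and no degenerate point.

Fix a neckpinch $x_0\in\wM$ of $g$ and a late time $t_1$. Let $N=N_{t_1}$ be as in \eqref{EqN}. For large $j$, the flow of $g_j$ also satisfies \eqref{EqN} on $N$ at time $t_1$, and it has $u(x_0,t_1)<T$. Let $\dt$ be given by Corollary \ref{CorCone} for $K=2CA$, with $C$ as in \eqref{EqN}. We claim that if $t_1$ is late enough and $j$ is large, then $\mu<\dt$ on $N\times[t_1,T(g_j))$.

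As long as $\mu\le\dt$ on $N$, Corollary \ref{CorCone}(1) at $x_0$ gives
\begin{equation}\label{EqT}
t<u(x_0,t)\le T+C'Ar_1^2/\tau_1.
\end{equation}
By the choice of $A$, we then have $u-t\ge r_1^2/\tau_1$ on $\partial N$. As after \eqref{EqCollar}, this implies $\mu\le CA\tau_1^{-1/4}$ on $\partial N$.

Suppose that the claim fails for a sequence $t_1\to T$. Blow up at a first point where $\mu=\dt$. At this point $m=\dt$, and the limit is a $\kappa$-solution. If $\partial N$ stays at bounded distance, the limit has a zero sectional curvature. Otherwise every point of the limit is the center of a neck, so the limit has two ends. In both cases it is a cylinder. Then \eqref{EqFar} gives $\dt\le e^{-3}\dt+o(1)$, which is false. This proves the claim.

Since $t_1$ can be arbitrarily late, \eqref{EqT} gives $\limsup T(g_j)\le T$. Together with continuous dependence, this gives $T(g_j)\to T$. By Corollary \ref{CorCone}(2), at each point of $N$ the quantity $e^{s/8}m$ stays bounded below. So no point of $N$ is degenerate for $g_j$.

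Apply this to each of the finitely many neckpinches of $g$. Outside the projections of the sets $N$, the flow of $g$ has bounded curvature. Since $T(g_j)\to T$ and $|\partial_tR|\le C(1+R^2)$, the same is true for $g_j$ when $j$ is large. Hence $g_j$ has no degenerate point.
\end{proof}

\appendix
\section{Linear analysis on the cylinder}

A solution of the heat equation on $\cC$ can be expanded in spherical harmonics. A coefficient of degree $l$ equals $|t|^{l(l+1)/2}$ times a solution of the heat equation on $\R$.

\subsection{The linearized curvature equations}\label{AppCurv}
\begin{proof}[Proof of \eqref{EqModes}]
Take a sequence with $\mu\to0$ and $s-s_0\to\infty$. The normalized flows converge to $\cC$. By \eqref{EqStep}, the definition of $\mu$, and interior estimates for \eqref{EqLin}, the quantities $(u,P,\nabla e)/\mu$ subconverge smoothly. Call the limit $(u,P,B)$, and write $B_X$ for the limit of $\nabla_Xe/\mu$. For $t\le-1$,
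\[
|t|^{-1}|u|+|P|+|t|^{1/2}|B|\le C|t|^{1/4}\big(1+|z|/|t|^{1/2}\big)^q.
\]

The limit satisfies $\Box u=0$, $\Box p=0$ and $\Box P^\circ=-2P^\circ/|t|$. We use the heat kernel representation from an initial time tending to $-\infty$. The growth bound shows that $p$ is constant and that
\[
u=a_0+a_1z+a_2(z^2+2t)+|t|\psi(\theta),
\]
where $\psi$ is a spherical harmonic of degree one. It also shows that the subsolution $|t|^{-2}|P^\circ|$ vanishes.

The identity $\dv S=0$ gives, in the limit,
\[
\tr B=\lambda u_z,\qquad B_{\partial_z}=-\dv P=0.
\]
So $B$ is tangent to the spheres. By \eqref{EqLin}, the one-form $e^\flat$ solves the Hodge heat equation up to quadratic terms. Hence the symmetric part of $B$ solves the Lichnerowicz heat equation. Its trace-free part $B^\circ$ satisfies $\Box B^\circ=-B^\circ/|t|$, and therefore vanishes by the same argument. Thus $B=\frac12\lambda u_zg_S+\omega J$, where $J$ is the rotation by $\pi/2$.

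Now pass to the limit in the Ricci identity for $e$. For $X,X'$ tangent to the spheres, we get
\[
(\nabla_XB)_{X'}=(\nabla_{X'}B)_X,\qquad -(\nabla_{\partial_z}B)_X=\tfrac12\lambda(p-P)X.
\]
The second identity gives $p=-4a_2$. The first shows that $\omega$ is constant on each sphere. Before passing to the limit we have $\int_{S^2}de^\flat=0$, so $\omega=0$.

It remains to show that $\psi=0$. Return to the sequence, at time $-1$. On a bounded piece of the neck, which is simply connected, we have $de^\flat=O(\mu)$. So $e^\flat=df+O(\mu)$ for some function $f$, with the same bound on derivatives. A level sphere $\Sigma$ of $f$ has unit normal $e+O(\mu)$ and second fundamental form $O(\mu)$. Its Gauss curvature is therefore
\[
K_\Sigma=\lambda/2+O(\mu^2).
\]
The Kazdan--Warner identity \cite{BE} says that $\int_\Sigma X(K_\Sigma)=0$ for every conformal vector field $X$ on $\Sigma$. These fields converge to the conformal fields of the round sphere. Dividing by $\mu$ and letting $X\to\nabla\psi$, we obtain $\int|\nabla\psi|^2=0$.
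\end{proof}

\subsection{The linearized Ricci--DeTurck flow}\label{AppLin}
\begin{proof}[Proof of Lemma \ref{LmLinear}]
Write $h=a\,g_S(t)+h'$, where $h'$ consists of the trace-free spherical, the mixed and the $dz^2$ components. The equation $\Box h=2\Rm(h)$ preserves this decomposition. It gives
\[
\Box|h'|\le0,\qquad \Box(|t|a)=0.
\]
The spherical mean $f(z,t)$ of $|t|a$ solves the heat equation on $\R$, and $c_i(h)=\partial_z^if(0,0)/i!$. This proves the formulas for the eigenvalues.

Suppose that the three coefficients vanish and that $\|h\|=1$. Taylor's formula gives $|f|\le C(|z|+|t|^{1/2})^3$. The spectral gap of $S^2$ gives $\big||t|a-f\big|\le C|t|(1+|z|)^3$. Finally, $|h'|\le C(1+|z|)^3$. Altogether,
\[
|h|\le C\big(1+|z|/|t|^{1/2}\big)^3\qquad\text{for }-1\le t<0.
\]
Interior Schauder estimates complete the proof.
\end{proof}

\section{Coordinates on a degenerate neck}\label{AppChart}
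\begin{proof}[Proof of Lemma \ref{LmChart}]
Rescale by $r$, and put $Y=r^{-c}$. Consider the points within distance $10Y$ of $x$, during the rescaled times $[-1,-e^{-4}]$. By the definition of $K$-degeneracy and interior estimates for \eqref{EqLin}, the quantities $\lambda-|t|^{-1}$, $P$ and $\nabla e$ are $O(\eta)$ there, together with their derivatives. Here $\eta=r^{1/2}Y^q=r^{49/100}$.

As in Appendix \ref{AppCurv}, there is a sphere $\Sigma$ through $x$ at time $-1$ with normal $e+O(\eta)$ and Gauss curvature $\frac12+O(\eta)$. For the model $\cC/\Z_2$, the involution $\iota$ is free and preserves orientation, so it reverses $e$. In this case we make $f$ odd and take $\Sigma=\{f=0\}$ instead.

The normalized Ricci flow on $\Sigma$ converges exponentially to a round metric that is $O(\eta)$-close to the induced metric. We use it to identify $\Sigma$ with $S^2$. In the quotient case $\iota$ becomes the antipodal map. Extend these coordinates by the flow of $e$. Since the Lie derivative of $g$ along $e$ is $O(\eta)$, the metric is $O(Y\eta)$-close to $\bar g(-1)$ on $|z|\le5Y$. We have $\Ric=\frac12\lambda(g-e^\flat\otimes e^\flat)+O(\eta)$ and $\partial_te=O(\eta)$. So in the same coordinates the flow stays $O(Y\eta)$-close to $\bar g(t)$ on the whole time interval.

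Do this at the scales $r=e^{-j}$. Two consecutive charts both send $\partial_z$ to $\pm e+O(\eta)$, and their central spheres are $O(\eta)$-close. The transition between these spheres is an isometry up to $O(\eta)$, and hence is $O(\eta)$-close to an element of $O(3)$. Compose the later chart with the corresponding isometry of the cylinder. Integrating along $e$ shows that the transition map is then $O(Y\eta)$-close to the identity.

On the overlap of the two time intervals, we interpolate between the charts along short geodesics. This is equivariant in the quotient case. It changes the metric and the time vector field by $O(Y\eta)$. Since $Y\eta\le r^{1/4}$, the lemma follows.
\end{proof}

\begin{thebibliography}{DHS}
\bibitem[AIK]{AIK} S. Angenent, J. Isenberg, D. Knopf, \emph{Degenerate neckpinches in Ricci flow}, J. Reine Angew. Math. 709 (2015).
\bibitem[AK]{AK} S. Angenent, D. Knopf, \emph{Precise asymptotics of the Ricci flow neckpinch}, Comm. Anal. Geom. 15 (2007).
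\bibitem[B1]{B1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem[B2]{B2} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem[BK]{BK} R. Bamler, B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).
\bibitem[BE]{BE} J.-P. Bourguignon, J.-P. Ezin, \emph{Scalar curvature functions in a conformal class of metrics and conformal transformations}, Trans. Amer. Math. Soc. 301 (1987).
\bibitem[CM]{CM} T. Colding, W. Minicozzi, \emph{Estimates for the extinction time for the Ricci flow on certain 3-manifolds and a question of Perelman}, J. Amer. Math. Soc. 18 (2005).
\bibitem[DHS]{DHS} J. M. Daniels-Holgate, O. Hershkovits, G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.
\bibitem[FL]{FL} H. Fang, Y. Li, \emph{Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow}, preprint, 2025.
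\bibitem[FK]{FK} S. Filippas, R. Kohn, \emph{Refined asymptotics for the blowup of $u_t-\Delta u=u^p$}, Comm. Pure Appl. Math. 45 (1992).
\bibitem[GI]{GI} D. Garfinkle, J. Isenberg, \emph{Numerical studies of the behavior of Ricci flow}, Contemp. Math. 367 (2005).
\bibitem[GZ]{GZ} H.-L. Gu, X.-P. Zhu, \emph{The existence of Type II singularities for the Ricci flow on $S^{n+1}$}, Comm. Anal. Geom. 16 (2008).
\bibitem[H82]{H82} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem[H95]{H95} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II (1995).
\bibitem[HV]{HV} M. Herrero, J. Vel\'azquez, \emph{Generic behaviour of one-dimensional blow up patterns}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 19 (1992).
\bibitem[IKS]{IKS} J. Isenberg, D. Knopf, N. \v Se\v sum, \emph{Ricci flow neckpinches without rotational symmetry}, Comm. Partial Differential Equations 41 (2016).
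\bibitem[LM]{LM} J.-L. Lions, B. Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand. 8 (1960).
\bibitem[P1]{P1} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem[P2]{P2} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.
\bibitem[P3]{P3} G. Perelman, \emph{Finite extinction time for the solutions to the Ricci flow on certain three-manifolds}, arXiv:math/0307245.
\bibitem[SX1]{SX1} A. Sun, J. Xue, \emph{Generic dynamics of mean curvature flows with closed singularities}, arXiv:2104.03101.
\bibitem[SX2]{SX2} A. Sun, J. Xue, \emph{Generic mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy}, preprint.
\bibitem[SX3]{SX3} A. Sun, J. Xue, \emph{Mean curvature flows with cylindrical singularities II: stability and genericity}, arXiv:2609.19390.
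\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Nondegenerate neck pinches along the mean curvature flow}, arXiv:2603.11022.
\end{thebibliography}
\end{document}
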